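\documentclass{amsart}

\title[Almost Sure Scarring of Minimal Hypersurfaces]{Almost Sure Scarring of Minimal Hypersurfaces in Closed Manifolds of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{abstract}
    We prove that, for almost every metric in a conformal class on a closed manifold $M^{n+1}$ $(n\geq 2)$, every smooth strictly stable minimal hypersurface $S$ is a limit of normalized connected minimal hypersurfaces of diverging area. The convergence takes place at the rate $1/\mathrm{area}$, which is the best possible. Scarring was discovered by A. Song and X. Zhou for Baire generic metrics, with $n\leq 6$ and a logarithmic rate. We also show that the remainder in Song's cylindrical Weyl law converges to a constant.
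\end{abstract}

\maketitle

\section{Introduction}

    Yau's conjecture \cite{Yau} on the abundance of closed minimal hypersurfaces was proved in dimensions $3\leq n+1\leq 7$ by F.C. Marques and A. Neves \cite{MN} under positive Ricci curvature, by K. Irie, Marques and Neves \cite{IMN} for generic metrics, and by A. Song \cite{Song} in general. One may next ask how these hypersurfaces are distributed when their area is large.

    For generic metrics in the same dimensions, Marques, Neves and Song \cite{MNS} found a sequence that equidistributes on average. Song and X. Zhou showed that the opposite behavior, known as scarring, occurs as well. We write $|\Sigma|$ for the area of $\Sigma$.

    \begin{theorem}[Generic scarring, \cite{SZ}]
        Let $M^{n+1}$ be closed with $3\leq n+1\leq 7$, and let $g$ be a $C^\infty$-generic metric. For every connected, closed, embedded, two-sided, stable minimal hypersurface $S$, there are connected closed embedded minimal hypersurfaces $\Sigma_k\subset M\setminus S$ such that $|\Sigma_k|\to\infty$ and the varifold distance between $\Sigma_k/|\Sigma_k|$ and $S/|S|$ is at most $1/\log|\Sigma_k|$.
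    \end{theorem}

    This theorem leaves three questions open. The first is whether scarring occurs when $n\geq 7$, where min-max hypersurfaces may be singular and the perturbation arguments based on bumpy metrics break down. The second is the true rate of convergence. The third is whether scarring has positive probability, since a residual set can be null. We answer all three for smooth strictly stable $S$.

    Fix a closed connected Riemannian manifold $(M^{n+1},g_*)$ and an orthonormal basis $\{e_k\}$ of Laplace eigenfunctions. Choose $a_k>0$ with $\sum_k a_k\|e_k\|_{C^r}<\infty$ for every $r$. For independent standard Gaussian variables $\xi_k$, put
    \begin{equation}\label{eq:random}
        w=\sum_k a_k\xi_k e_k,\qquad g^w=e^{2w/n}g_* .
    \end{equation}
    The metric $g^w$ is almost surely smooth, and its law charges every open subset of the conformal class.

    \begin{theorem}[Main Theorem]
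        Let $n\geq 2$. Almost surely, the following holds in $(M,g^w)$. For every smooth, closed, connected, embedded, strictly stable minimal hypersurface $S$, there are a constant $C$ and connected minimal hypersurfaces $\Sigma_k\subset M\setminus S$, with singular sets of dimension at most $n-7$, such that $|\Sigma_k|\to\infty$ and
        \begin{equation}\label{eq:main}
            \left|\frac{1}{|\Sigma_k|}\int_{\Sigma_k}F-\frac{1}{|S|}\int_S F\right|\leq \frac{C\,\|F\|_{C^1}}{|\Sigma_k|}\qquad\text{for all } F\in C^1(M).
        \end{equation}
        Moreover, $\Sigma_k/|\Sigma_k|\to S/|S|$ as varifolds.
    \end{theorem}

    A one-sided $S$ is called strictly stable if its two-sided double cover is. The rate in \eqref{eq:main} cannot be improved for any metric (Remark \ref{rmk:sharp}). We do not prove scarring for \emph{every} metric, and we do not treat singular $S$.

    The proof gives a sharp form of the Weyl law for cylindrical ends. Let $K$ be a compact connected manifold with nonempty boundary, let $\mathrm{Cyl}(K)$ be $K$ with the product $\partial K\times[0,\infty)$ attached, and let $A$ be the largest area of a component of $\partial K$. Song \cite{Song} proved that the widths of $\mathrm{Cyl}(K)$ satisfy
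    \begin{equation}\label{eq:song}
        \omega_{p+1}-\omega_p\geq A,\qquad pA\leq\omega_p\leq pA+Cp^{\frac{1}{n+1}}.
    \end{equation}

    \begin{theorem}\label{thm:weyl}
        The sequence $\omega_p(\mathrm{Cyl}(K))-pA$ converges to a finite limit.
    \end{theorem}

    Let us describe the proof of the Main Theorem. As in \cite{Song} and \cite{SZ}, we cut $M$ along $S$ and attach long necks. The $p$-width of the resulting manifold is $pA+O(1)$, and its min-max hypersurfaces stay out of the necks, except for components in a central zone.

    We then enlarge the metric away from $S$ and in the central zone. The width changes by an amount that is bounded independently of $p$. So for most values of the parameter its derivative is bounded, and this derivative controls the mass of a min-max hypersurface away from $S$. This is a form of Struwe's monotonicity trick \cite{Struwe}.

    Derivatives of widths were computed in \cite{MNS} and \cite{SZ} along generic paths of metrics, using the nondegeneracy of smooth minimal hypersurfaces. We differentiate the Allen--Cahn widths instead, where analyticity replaces nondegeneracy. This works along every path and in every dimension.

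\section{Preliminaries}

    \subsection{Widths and the Allen--Cahn Equation}

        From now on, a \textbf{minimal hypersurface} is a compact connected set that supports a stationary integral $n$-varifold of multiplicity one whose singular set has dimension at most $n-7$.

        Let $(N^{n+1},G)$ be closed and connected. The space of mod $2$ boundaries $\partial\Omega$, with the flat topology, is doubly covered by the space of Caccioppoli sets $\Omega$. Let $\bar\lambda$ be the class of this cover. A \textbf{$p$-sweepout} is a continuous map $\Phi$ from a finite complex to the space of boundaries that has no concentration of mass and satisfies $\Phi^*\bar\lambda^p\neq0$. The \textbf{$p$-width} $\omega_p(N,G)$ is the infimum, over all $p$-sweepouts, of the largest mass of a slice (\cite{Gromov}, \cite{Guth}, \cite{MN}). By the Borsuk--Ulam argument, every $p$-sweepout has a slice $\partial\Omega$ such that $\Omega$ bisects $p$ prescribed absolutely continuous finite measures.

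        Let $W$ be an even double-well potential that equals $(1-v^2)^2/4$ on $[-2,2]$, let $\kappa=\int_{-1}^1\sqrt{2W}$, and put
        \begin{equation}
            E_\eps(v,G)=\int_N\Big(\frac{\eps}{2}|\nabla v|^2+\frac{W(v)}{\eps}\Big)\,d\mathrm{vol}_G .
        \end{equation}
        Let $c_\eps(p,G)$ be the min-max value of $E_\eps$ over the compact symmetric subsets of $H^1(N)$ of cohomological index at least $p+1$. We use three known results, which hold for all $n\geq2$.

        \begin{itemize}
            \item[(A)] (\cite{GG}) If $c_\eps(p,G)<E_\eps(0,G)$, then $E_\eps$ has a critical point $v$ with $|v|\leq1$, energy $c_\eps(p,G)$ and Morse index at most $p$.
            \item[(B)] (\cite{Dey}) $c_\eps(p,G)\to\kappa\,\omega_p(N,G)$ as $\eps\to0$.
            \item[(C)] (\cite{HT}, \cite{TW}, \cite{Guaraco}) Let $v_\eps$ be critical points with $|v_\eps|\leq1$, bounded energy and bounded index, where $\eps\to0$. Along a subsequence, there is a varifold $V=\sum_i m_i\Sigma_i$, a finite sum of minimal hypersurfaces with positive integer multiplicities, such that the energy measures converge to $\kappa\|V\|$. The measures $\eps|\nabla v_\eps|^2d\mathrm{vol}$, lifted to the Grassmann bundle by the planes $(\nabla v_\eps)^\perp$, converge to $\kappa V$.
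        \end{itemize}

        For a symmetric $2$-tensor $b$ and an $n$-varifold $V$, we write
        \begin{equation}
            V[b]=\frac12\int\tr_P b\;dV(x,P).
        \end{equation}
        This is the derivative of the mass when the metric varies in the direction $b$. If $V$ is stationary, then $V[b]=0$ whenever $b$ is a Lie derivative of the metric.

    \subsection{Stationary Varifolds in Foliated Regions}

        Let $t$ be a continuous function on a Riemannian manifold. Suppose that, for an interval $J$, the set $\{t\in J\}$ is a product $B\times J$ with $B^n$ closed, on which the metric is smooth and has the form
        \begin{equation}\label{eq:fol}
            f^2dt^2+h_t,\qquad d\mathrm{vol}_{h_t}=e^{U}\mu .
        \end{equation}
        Here $\mu$ is a fixed density on $B$, and $f$ and $U$ are functions on $B\times J$. Let $\theta$ be the angle between a hyperplane $P$ and the level set of $t$.

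        Let $X$ be a vector field on $B$, extended independently of $t$. The Lie derivatives of \eqref{eq:fol} along $\partial_t$ and along $X$ have no mixed terms. Therefore
        \begin{align}
            \dv_P(\zeta(t)\partial_t)&=\zeta'\sin^2\theta+\zeta\,\big(\partial_tU+O(\sin^2\theta)\big),\label{eq:div1}\\
            \dv_PX&=\dv_{h_t}X+O\big(\|X\|_{C^1}\sin^2\theta\big).\label{eq:div2}
        \end{align}

        The next lemma is a version of the maximum principles in \cite{SW} and \cite{White}.

        \begin{lemma}\label{lem:max}
            Let $V$ be a stationary $n$-varifold with compact support. Let $t_0$ be an interior point of $J$, and put $L=\{t=t_0\}$.
            \begin{itemize}
                \item[(a)] If $t\leq t_0$ on $\spt V$ and $\partial_tU>0$ on $L$, then $\spt V\cap L=\emptyset$.
                \item[(b)] Suppose that $t\geq t_0$ on $\spt V$, that $\partial_tU=0$ on $L$, and that the density of $V$ is at least some $c>0$ on $\spt V$. Then $\spt V\cap L$ is open and closed in $\spt V$.
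            \end{itemize}
        \end{lemma}
        \begin{proof}
            (a) Take $t_1<t_0$ close to $t_0$. Let $\zeta=\exp(-1/(t-t_1))$ for $t>t_1$ and $\zeta=0$ otherwise. Since $\zeta'/\zeta$ is large, \eqref{eq:div1} is positive on $\{t_1<t\leq t_0\}$. So $V$ has no mass there.

            (b) Assume $t_0=0$, so that $|\partial_tU|\leq C|t|$. Apply \eqref{eq:div1} with $\zeta=s(2-t/s)_+^2$. For small $s>0$, the term $\zeta\,O(\sin^2\theta)$ is absorbed by $\zeta'\sin^2\theta$, and we get
            \begin{equation}\label{eq:tilt}
                \int_{\{t\leq s\}}\sin^2\theta\,dV\leq Cs^2 .
            \end{equation}

            Let $V_1$ be the restriction of $V$ to $\{t>0\}$. Let $\eta$ be smooth, zero near $0$ and equal to $1$ on $[1,\infty)$. For any vector field $Y$, test the stationarity of $V$ with $\eta(t/s)Y$. By \eqref{eq:tilt} and the Cauchy--Schwarz inequality, the term containing $\eta'$ is at most $C\,\|V\|(\{0<t<s\})^{1/2}$, which tends to $0$ with $s$. Hence $V_1$ is stationary. By upper semicontinuity, its density is at least $c$ on all of $\spt V_1$.

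            The theorem of Solomon and White \cite{SW} says that if the support of a stationary $n$-varifold lies on one side of a smooth connected minimal hypersurface and touches it, then the support contains it. So if $\spt V_1$ met $L$, it would contain a component of $L$. The density bound would then give $\|V_1\|(L)>0$, which is false. Thus $\spt V$ is the disjoint union of the closed sets $\spt V_1$ and $\spt V\cap L$.
        \end{proof}

    \subsection{The Collar of a Strictly Stable Hypersurface}\label{sec:collar}

        Let $S\subset(M,g)$ be as in the Main Theorem, and let $\hat M$ be the metric completion of $M\setminus S$. Its boundary consists of two copies of $S$, or of the connected double cover of $S$. In both cases, all boundary components have the same area $A$.

        Let $\psi>0$ be the first eigenfunction of the Jacobi operator on $\partial\hat M$, with eigenvalue $\lambda>0$. The normal graphs of $t\psi$ foliate a collar of $\partial\hat M$, and their mean curvature is $\lambda\psi t+O(t^2)$. We identify these graphs with each other by their orthogonal trajectories. For small $\delta>0$, this gives a collar $\partial\hat M\times[0,2\delta]$ on which
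        \begin{equation}\label{eq:collar}
            g=f^2dt^2+h_t,\qquad d\mathrm{vol}_{h_t}=e^{u}d\mathrm{vol}_{h_0},\qquad \partial_tu\geq ct,\qquad |u|\leq Ct^2,
        \end{equation}
        with $c>0$. We set $t=2\delta$ outside the collar. For a minimal hypersurface $\Sigma\subset M\setminus S$, define its \textbf{outer mass} by
        \begin{equation}
            \mathbf{m}(\Sigma)=|\Sigma\cap\{t\geq\delta/2\}| .
        \end{equation}

        \begin{lemma}\label{lem:collar}
            There is a constant $C$ such that every minimal hypersurface $\Sigma\subset M\setminus S$ satisfies
            \begin{gather}
                C^{-1}\leq\mathbf{m}(\Sigma),\qquad C^{-1}\mathbf{m}(\Sigma)\leq\int_\Sigma\dist(\cdot,S)\leq C\,\mathbf{m}(\Sigma),\label{eq:c1}\\
                \int_{\Sigma\cap\{t\leq\delta/2\}}\sin^2\theta\leq C\,\mathbf{m}(\Sigma),\label{eq:c2}\\
                \left|\int_\Sigma F-\frac{|\Sigma|}{|S|}\int_SF\right|\leq C\,\mathbf{m}(\Sigma)\,\|F\|_{C^1}\qquad\text{for all }F\in C^1(M).\label{eq:c3}
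            \end{gather}
            The constants $\delta$ and $C$ can be chosen uniformly for all pairs $(g,S)$ that are $C^\infty$-close to a given one.
        \end{lemma}
        \begin{proof}
            By Lemma \ref{lem:max}(a), $\Sigma$ meets $\{t\geq\delta\}$. The monotonicity formula then gives the first inequality.

            Apply \eqref{eq:div1} with $\zeta=e^{\Lambda t}$ on $[0,\delta/2]$, cut off to vanish for $t\geq\delta$. If $\Lambda$ is a large constant, the divergence is at least $ct+\sin^2\theta$ on $\{t\leq\delta/2\}$. It is bounded elsewhere. Hence
            \begin{equation}\label{eq:c4}
                \int_{\Sigma\cap\{t\leq\delta/2\}}(t+\sin^2\theta)\leq C\,\mathbf{m}(\Sigma).
            \end{equation}
            Since $t$ is comparable to $\dist(\cdot,S)$, this proves \eqref{eq:c1} and \eqref{eq:c2}.

            For \eqref{eq:c3}, we may assume that $\int_SF=0$. Solve $\Delta_Sz=F|_S$, with $\|z\|_{C^2}\leq C\|F\|_{C^1}$, and let $X$ be the lift of $\nabla z$ to $\partial\hat M$. By \eqref{eq:div2},
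            \begin{equation}
                \dv_PX=F+O\big(\|F\|_{C^1}(t+\sin^2\theta)\big)\qquad\text{on }\{t\leq\delta/2\}.
            \end{equation}
            Cut off $X$ between $t=\delta/2$ and $t=\delta$. Then \eqref{eq:c3} follows from stationarity and \eqref{eq:c4}.

            All the constants depend only on $\lambda$ and on finitely many derivatives of $(g,S)$.
        \end{proof}

        \begin{definition}
            We say that $S$ is a \textbf{scar} of $(M,g)$ if there are minimal hypersurfaces $\Sigma_k\subset M\setminus S$ with $|\Sigma_k|\to\infty$ and $\sup_k\int_{\Sigma_k}\dist(\cdot,S)<\infty$.
        \end{definition}

        By Lemma \ref{lem:collar}, such a sequence satisfies \eqref{eq:main} and converges to $S$ as varifolds after normalization. So it suffices to prove that, almost surely, every strictly stable $S$ is a scar.

\section{Min-max Hypersurfaces along a Path of Metrics}

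    \subsection{The Derivative of a Width}

        A dot denotes the derivative in $\tau$.

        \begin{proposition}\label{prop:der}
            Let $G_\tau$, $\tau\in[0,1]$, be a smooth path of metrics on a closed connected manifold $N^{n+1}$, $n\geq2$, and let $p\geq1$. There is a bounded measurable function $D$ on $[0,1]$ with
            \begin{equation}
                \int_0^1D\,d\tau\leq\omega_p(N,G_1)-\omega_p(N,G_0)
            \end{equation}
            and with the following property. For almost every $\tau$, there is a sum $V=\sum_im_i\Sigma_i$ of minimal hypersurfaces of $(N,G_\tau)$ such that
            \begin{equation}
                \|V\|(N)=\omega_p(N,G_\tau)\qquad\text{and}\qquad V[\dot G_\tau]\leq D(\tau).
            \end{equation}
        \end{proposition}
        \begin{proof}
            Write $E(v,\tau)=E_\eps(v,G_\tau)$ and $c_\eps(\tau)=c_\eps(p,G_\tau)$. We have $|\partial_\tau E|\leq CE$, where $C$ depends only on the $C^1$ size of the path. So $\log c_\eps$ is $C$-Lipschitz. By (B), the functions $c_\eps$ are uniformly bounded and uniformly Lipschitz for small $\eps$. Since $E(0,\tau)\to\infty$ as $\eps\to0$, (A) applies for all $\tau$ once $\eps$ is small. We call a critical point with the properties in (A) a \emph{carrier}.

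            \emph{Step 1.} Fix a small $\eps$, and suppose that $G_\tau$ is a polynomial in $\tau$. We claim that if $c_\eps$ is differentiable at $\tau_0\in(0,1)$, then some carrier $v_0$ at $\tau_0$ satisfies $\partial_\tau E(v_0,\tau_0)\leq c_\eps'(\tau_0)$.

            Take carriers $v_i$ at parameters $\tau_i\downarrow\tau_0$. By elliptic estimates, a subsequence converges in $C^{2,\alpha}$ to a critical point $v_0$. The index is lower semicontinuous, so $v_0$ is a carrier. Suppose that $c_\eps'(\tau_0)<b<\partial_\tau E(v_0,\tau_0)$ for some $b$. Then, for large $i$, the pair $(v_i,\tau_i)$ belongs to
            \begin{equation}
                \mathcal{Z}=\big\{(v,\tau):\ \partial_vE(v,\tau)=0,\ \ \tau>\tau_0,\ \ E(v,\tau)-c_\eps(\tau_0)<b(\tau-\tau_0)\big\}.
            \end{equation}

            Near $(v_0,\tau_0)$, the Euler--Lagrange operator is a real-analytic Fredholm map from $C^{2,\alpha}\times\R$ to $C^{\alpha}$. By Lyapunov--Schmidt reduction, $\mathcal Z$ is locally a semianalytic subset of a finite-dimensional analytic manifold. The curve selection lemma \cite{Loj} gives an analytic arc $(v(s),\tau(s))$ that starts at $(v_0,\tau_0)$ and lies in $\mathcal Z$ for $s>0$. Along this arc, $dE/ds=\partial_\tau E\cdot\tau'(s)$, and $\tau'(s)>0$ for small $s>0$. Therefore
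            \begin{equation}
                \lim_{s\downarrow0}\frac{E(v(s),\tau(s))-c_\eps(\tau_0)}{\tau(s)-\tau_0}=\partial_\tau E(v_0,\tau_0)>b .
            \end{equation}
            This contradicts the definition of $\mathcal Z$, and the claim follows.

            \emph{Step 2.} Keep $\eps$ fixed, and let the path be arbitrary. Its Bernstein polynomials $G^k_\tau$ converge to it in $C^1([0,1];C^r)$ for every $r$. The corresponding min-max values $c^k_\eps$ are uniformly Lipschitz and converge to $c_\eps$. Put $D_\eps=\liminf_k(c^k_\eps)'$. This function is bounded independently of $\eps$, and Fatou's lemma gives
            \begin{equation}
                \int_0^1D_\eps\,d\tau\leq c_\eps(1)-c_\eps(0).
            \end{equation}
            For almost every $\tau$, apply Step 1 along a subsequence that realizes the lower limit, and let $k\to\infty$. We obtain a carrier $v_\eps$ for $G_\tau$ with $\partial_\tau E(v_\eps,\tau)\leq D_\eps(\tau)$.

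            \emph{Step 3.} Fix a sequence $\eps\to0$ and put $D=\kappa^{-1}\liminf D_\eps$. The bound on $\int D$ follows from (B) and Fatou's lemma. For almost every $\tau$, apply (C) along a subsequence that realizes this lower limit. By (B), the limit $V$ has mass $\omega_p(N,G_\tau)$. Finally, by (C),
            \begin{equation}
                \partial_\tau E(v_\eps,\tau)=\frac12\int_N\Big[\Big(\frac\eps2|\nabla v_\eps|^2+\frac{W(v_\eps)}{\eps}\Big)\tr\dot G_\tau-\eps\,\dot G_\tau(\nabla v_\eps,\nabla v_\eps)\Big]
            \end{equation}
            converges to $\kappa V[\dot G_\tau]$.
        \end{proof}

    \subsection{Manifolds with Long Necks and Their Widths}\label{sec:neck}

        Let $(g_\tau,S_\tau)$, $\tau\in[0,1]$, be a smooth path of metrics on $M$ with strictly stable minimal hypersurfaces. In the rest of this section, we assume that $|S_\tau|$ is constant.

        The collars of Section \ref{sec:collar} depend smoothly on $\tau$. After pulling back by a path of diffeomorphisms, we may therefore regard the $g_\tau$ as metrics on a fixed connected component $K$ of $\hat M$. They have the form \eqref{eq:collar} on a fixed collar $B\times[0,2\delta]$, where $B=\partial K$. Each component of $B$ has area $A$ for all $\tau$. We omit the dependence of $f$, $h_t$ and $u$ on $\tau$ from the notation.

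        Write $h_t=e^{2u/n}k_t$, so that $k_t$ has the same volume form as $h_0$. Extend $f>0$ and $k_t$ to $t<0$, smoothly in all variables, in such a way that
        \begin{itemize}
            \item the volume form of $k_t$ is still independent of $t$;
            \item for $t\leq-1$, we have $f=1$ and $k_t$ is independent of $t$.
        \end{itemize}

        For each large integer $j$, choose a smooth function $\rho_j:\R\to(0,\infty)$ such that
        \begin{equation}
            \rho_j(t)=t\ \text{ for }t\geq2/j,\qquad 0\leq\rho_j'\leq1,\qquad|\rho_j''|\leq Cj,
        \end{equation}
        and such that $\rho_j'(t)>0$ exactly when $t>-j-1$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. For a constant $\beta>0$ to be chosen, define on $B\times[-j-2,2\delta]$ the metric
        \begin{equation}\label{eq:G}
            G_{j,\tau}=e^{-\frac{2}{n}\beta(1-\tau)\chi(t+j)}\Big(f^2dt^2+e^{\frac2n u(x,\rho_j(t))}k_t\Big).
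        \end{equation}
        It equals $g_\tau$ where $t\geq2/j$, so it extends to $K\cup(B\times[-j-2,0])$. It is independent of $t$ where $t\leq-j-1$. Hence it defines a smooth metric on the double $M_j$ of this manifold. We regard $t$ as a function on $M_j$, and we call $Z=\{t\leq-j-1\}$ the \textbf{central zone}.

        These metrics have the following properties.
        \begin{itemize}
            \item[(i)] In the notation of \eqref{eq:fol}, $U=u(x,\rho_j(t))-\beta(1-\tau)\chi(t+j)$. So $\partial_tU>0$ for $-j-1<t<2\delta$.
            \item[(ii)] Where $t\leq2/j$, the function $u(x,\rho_j(t))$ is $O(j^{-2})$, its first derivatives are $O(j^{-1})$, and its second derivatives are bounded. Thus the $G_{j,\tau}$ have uniformly bounded geometry. On compact subsets of $K\cup(B\times(-\infty,0])$, they converge in $C^1$, uniformly in $\tau$, to a metric $G_{\infty,\tau}$. This metric equals $g_\tau$ on $K$ and $f^2dt^2+k_t$ where $t\leq0$.
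            \item[(iii)] On $Z$, we have $\frac12\tr_P\dot G_{j,\tau}\geq\beta-C_1$ for every hyperplane $P$, where $C_1$ is independent of $j$, $\tau$ and $\beta$. We fix $\beta=C_1+1$.
        \end{itemize}

        \begin{lemma}\label{lem:width}
            There is a constant $C_0$ with the following property. For every $p$, all sufficiently large $j$ and all $\tau\in[0,1]$,
            \begin{equation}
                pA-1\leq\omega_p(M_j,G_{j,\tau})\leq pA+C_0 .
            \end{equation}
        \end{lemma}
        \begin{proof}
            For the upper bound, we combine polynomial sweepouts with a decomposition into cells, as in \cite{Guth} and \cite{LMN}. The point is that one decomposition serves for all $p$.

            The metrics $G_{j,\tau}$ are uniformly equivalent on $K$. So we can fix a smooth triangulation of $K$, and a nonconstant affine function on each top-dimensional simplex, such that every level set has area at most $A$ for all $j$ and $\tau$. Decompose $M_j$ into the simplices of the two copies of $K$ and the components of the two copies of $B\times[-j-2,0]$. On the latter cells we use the function $t$, whose level sets have area at most $A(1+Cj^{-2})$. The total area of the boundaries of the cells is at most a constant $C_2$ independent of $j$ and $\tau$.

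            Add constants to these functions so that their ranges are disjoint. Together they define an almost everywhere defined function $q$ on $M_j$. For a nonzero real polynomial $Q$ of degree at most $p$, put $\Omega_Q=\{Q\circ q>0\}$. This set depends continuously on $Q$ in $L^1$, and $\Omega_{-Q}$ is its complement up to a null set. So $Q\mapsto\partial\Omega_Q$ defines a map on $\mathbb{RP}^p$ that pulls $\bar\lambda$ back to the generator.

            Each $\partial\Omega_Q$ lies in the union of the boundaries of the cells and at most $p$ level sets, each inside a single cell. Hence the map has no concentration of mass and is a $p$-sweepout. Its slices have mass at most $C_2+pA(1+Cj^{-2})$. This proves the upper bound with $C_0=C_2+1$.

            The lower bound is due to Song \cite{Song}, and we include the argument. Let $B_1$ be a component of $B$. Suppose that $\Omega$ fills half of the product $(B_1\times[0,\ell],dt^2+k_{-1})$ and has relative perimeter $\mathcal{P}\leq A$. Let $y(t)\in[0,1]$ be the fraction of $B_1\times\{t\}$ that lies in $\Omega$. The isoperimetric inequality on $B_1$ gives
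            \begin{equation}
                \int_0^\ell\min(y,1-y)\,dt\leq C .
            \end{equation}
            Since $\int y=\ell/2$, both $\{y\leq1/2\}$ and $\{y>1/2\}$ have measure at least $\ell/2-C$. For large $\ell$, the essential oscillation of $y$ is therefore at least $1-8C/\ell$. The perimeter is at least $A$ times the total variation of $y$, so $\mathcal{P}\geq A(1-8C/\ell)$. This last bound is trivially true if $\mathcal{P}>A$.

            Now divide $B_1\times[-j,-1]$ into $p$ pieces of length $\ell=(j-1)/p$. On this region, $G_{j,\tau}$ differs from the product metric by a factor $1+O(j^{-2})$. Every $p$-sweepout has a slice that bisects all $p$ pieces in the product measure. Its mass is at least $pA(1-8C/\ell)(1-Cj^{-2})$, which exceeds $pA-1$ for large $j$.
        \end{proof}

        \begin{proof}[Proof of Theorem \ref{thm:weyl}]
            By definition, $\omega_p(\mathrm{Cyl}(K))$ is the limit as $L\to\infty$ of the widths of $K\cup(\partial K\times[0,L])$, computed with relative cycles. The sweepout above gives $\omega_p\leq pA+C_2$, with $C_2$ independent of $p$ and $L$. By \eqref{eq:song}, the sequence $\omega_p-pA$ is nondecreasing. So it converges.
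        \end{proof}

    \subsection{Location of Minimal Hypersurfaces}

        The following lemma adapts the confinement argument of \cite{Song} to the metrics \eqref{eq:G} and to singular hypersurfaces.

        \begin{lemma}\label{lem:conf}
            Given $\Lambda>0$, the following holds for all sufficiently large $j$ and all $\tau\in[0,1]$. Every minimal hypersurface $\Sigma$ of $(M_j,G_{j,\tau})$ with $|\Sigma|\leq\Lambda$ is contained in $Z$ or in $\{t>2/j\}$. In the second case, $\Sigma$ is a minimal hypersurface of $(M,g_\tau)$ disjoint from $S_\tau$.
        \end{lemma}
        \begin{proof}
            If $\max_\Sigma t<\delta$, then $\Sigma\subset Z$ by (i) and Lemma \ref{lem:max}(a). So if the lemma fails, there are $j\to\infty$, $\tau_j\to\tau$ and minimal hypersurfaces $\Sigma_j$ of area at most $\Lambda$ that meet both $\{t\geq\delta\}$ and $\{t\leq2/j\}$.

            By (ii) and the monotonicity formula, there are $c,r_0>0$ independent of $j$ such that
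            \begin{equation}\label{eq:mono}
                |\Sigma_j\cap B_r(x)|\geq cr^n\qquad\text{for }x\in\Sigma_j\text{ and }r\leq r_0 .
            \end{equation}
            Since the $\Sigma_j$ are connected, their diameters are bounded. Hence, for large $j$, they lie in a fixed compact subset of one copy of $K\cup(B\times(-\infty,0])$.

            A subsequence converges to a varifold $V$. The metrics converge in $C^1$, so $V$ is stationary for $G_{\infty,\tau}$. By \eqref{eq:mono}, the density of $V$ has a positive lower bound on $\spt V$, and $\Sigma_j\to\spt V$ in the Hausdorff distance. Thus $\spt V$ is connected, meets $\{t\geq\delta\}$, and satisfies $t_0:=\min_{\spt V}t\leq0$.

            If $t_0<0$, then $G_{\infty,\tau}$ is smooth near $\{t=t_0\}$ and $\partial_tU=0$ there. If $t_0=0$, extend $g_\tau$ smoothly across $\{t=0\}$ in the form \eqref{eq:fol}. This extension has the same $1$-jet as $G_{\infty,\tau}$ at every point of $\spt V$, so $V$ is stationary for it, and again $\partial_tU=0$ on $\{t=t_0\}$.

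            In both cases, Lemma \ref{lem:max}(b) shows that $\spt V\cap\{t=t_0\}$ is open and closed in $\spt V$. It is nonempty and is not all of $\spt V$. This contradicts connectedness.
        \end{proof}

\section{Proof of Main Theorem}

    We first prove a deterministic statement for paths.

    \begin{definition}
        A smooth path $(g_\tau,S_\tau)$, $\tau\in[0,1]$, of metrics with strictly stable minimal hypersurfaces is \textbf{expanding} if there is $c>0$ such that
        \begin{equation}\label{eq:exp}
            \Sigma[\dot g_\tau]-\frac{|\Sigma|}{|S_\tau|}\,S_\tau[\dot g_\tau]\geq c\,\mathbf{m}(\Sigma)
        \end{equation}
        for every $\tau$ and every minimal hypersurface $\Sigma\subset M\setminus S_\tau$ of $g_\tau$.
    \end{definition}

    By \eqref{eq:c1}, this notion does not depend on the size of the collar.

    \begin{proposition}\label{prop:path}
        Along an expanding path, $S_\tau$ is a scar of $(M,g_\tau)$ for almost every $\tau$.
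    \end{proposition}
    \begin{proof}
        Multiplying $g_\tau$ by a smooth positive function of $\tau$, or pulling it back by a path of diffeomorphisms, changes \eqref{eq:exp} only by bounded factors. So we may assume that $|S_\tau|$ is constant and use the construction of Section \ref{sec:neck}. Since $S_\tau$ is minimal, $S_\tau[\dot g_\tau]=\frac{d}{d\tau}|S_\tau|=0$.

        For each $p$, choose $j=j(p)$ so large that Lemma \ref{lem:width} holds and Lemma \ref{lem:conf} holds with $\Lambda=pA+C_0$. Apply Proposition \ref{prop:der} to the path $G_{j,\tau}$ on $M_j$. We obtain a function $D_p$ with
        \begin{equation}\label{eq:Dp}
            \int_0^1D_p\,d\tau\leq C_0+1
        \end{equation}
        and, for almost every $\tau$, a varifold $V_p=\sum_im_i\Sigma_i$ such that
        \begin{equation}
            pA-1\leq\sum_im_i|\Sigma_i|\leq pA+C_0,\qquad V_p[\dot G_{j,\tau}]\leq D_p(\tau).
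        \end{equation}

        By Lemma \ref{lem:conf}, each $\Sigma_i$ either lies in $Z$ or is a minimal hypersurface of $(M,g_\tau)$ disjoint from $S_\tau$. We use (iii) for the first kind and \eqref{eq:exp} for the second. This gives
        \begin{equation}\label{eq:key}
            \sum_{\Sigma_i\subset Z}m_i|\Sigma_i|+c\sum_{\Sigma_i\not\subset Z}m_i\,\mathbf{m}(\Sigma_i)\leq D_p(\tau).
        \end{equation}
        In particular, $D_p\geq0$ almost everywhere. By \eqref{eq:Dp} and Fatou's lemma, $\liminf_pD_p(\tau)<\infty$ for almost every $\tau$.

        Fix such a $\tau$ at which every $V_p$ exists. Choose $R$ such that $D_p(\tau)\leq R$ for infinitely many $p$, and consider a large such $p$. By \eqref{eq:key}, the components outside $Z$ have total mass at least $pA-1-R$, and each of them has outer mass at most $R/c$. By \eqref{eq:c1}, each has outer mass at least $C^{-1}$, so the sum of their multiplicities is at most $CR/c$. One of them therefore satisfies
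        \begin{equation}
            |\Sigma_i|\geq\frac{c\,(pA-1-R)}{CR}\qquad\text{and}\qquad\mathbf{m}(\Sigma_i)\leq\frac Rc .
        \end{equation}
        Letting $p\to\infty$ and using \eqref{eq:c1} again, we conclude that $S_\tau$ is a scar.
    \end{proof}

    \begin{proof}[Proof of Main Theorem]
        Let $w_0\in C^\infty(M)$, and let $S_0$ be strictly stable for $g^{w_0}$. By the implicit function theorem, there is an open neighborhood $\mathcal W$ of $w_0$ such that, for $w\in\mathcal W$, the metric $g^w$ has a unique minimal hypersurface $S(w)$ in a fixed $C^{2,\alpha}$-neighborhood of $S_0$. It is strictly stable and depends smoothly on $w$. We shrink $\mathcal W$ so that the constants $\delta$ and $C$ of Lemma \ref{lem:collar} are uniform on it.

        Shrinking $\mathcal W$ further, choose a smooth function $\varphi_0\geq0$ such that, for every $w\in\mathcal W$, it vanishes on $S(w)$ and is at least $1$ on the corresponding set $\{t\geq\delta/2\}$. Choose a finite linear combination $\varphi$ of the $e_k$ with $C\|\varphi-\varphi_0\|_{C^1}\leq1/2$, the norm being taken in any of the metrics $g^w$, $w\in\mathcal W$.

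        Consider a segment $w+\tau\varphi$ in $\mathcal W$, and let $g_\tau=g^{w+\tau\varphi}$ and $S_\tau=S(w+\tau\varphi)$. Then $\Sigma[\dot g_\tau]=\int_\Sigma\varphi$ for every hypersurface $\Sigma$. Applying \eqref{eq:c3} to $F=\varphi-\varphi_0$, we find that every minimal hypersurface $\Sigma\subset M\setminus S_\tau$ satisfies
        \begin{equation}
            \int_\Sigma\varphi-\frac{|\Sigma|}{|S_\tau|}\int_{S_\tau}\varphi\ \geq\ \int_\Sigma\varphi_0-\frac12\mathbf{m}(\Sigma)\ \geq\ \frac12\mathbf{m}(\Sigma).
        \end{equation}
        So every compact segment of this kind is an expanding path, after an increasing affine change of parameter. By Proposition \ref{prop:path}, the set
        \begin{equation}
            \mathcal B=\{w\in\mathcal W:\ S(w)\text{ is not a scar of }(M,g^w)\}
        \end{equation}
        meets every line parallel to $\varphi$ in a Lebesgue null set.

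        We check that $\mathcal B$ is measurable. For integers $k$ and $R$, consider the pairs $(w,V)$ in which the varifold $V$ is a minimal hypersurface of $g^w$, is disjoint from $S(w)$, has area at least $k$, and satisfies $\int\dist(\cdot,S(w))\,d\|V\|\leq R$. These are Borel conditions on $(w,V)$. (By Allard's theorem, the singular set is the set of points of density greater than one.) The projection $\mathcal A_{k,R}$ of this set of pairs to $\mathcal W$ is analytic, hence universally measurable. Finally, $\mathcal B=\mathcal W\setminus\bigcup_R\bigcap_k\mathcal A_{k,R}$.

        The function $\varphi$ involves only finitely many $e_k$. So the law of \eqref{eq:random} has absolutely continuous conditional measures on the lines parallel to $\varphi$. By Fubini's theorem, $\mathcal B$ has probability zero.

        The space of pairs $(w,S)$ with $S$ strictly stable for $g^w$ is second countable in the smooth topology. It is therefore covered by countably many of the open sets $\{(w,S(w)):w\in\mathcal W\}$. Hence, almost surely, every strictly stable $S$ is a scar. Lemma \ref{lem:collar} now gives the conclusions of the theorem.
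    \end{proof}

    \begin{remark}\label{rmk:sharp}
        The rate in \eqref{eq:main} is optimal. Take a smooth $F\geq0$ that vanishes on $S$ and equals $1$ on $\{t\geq\delta/2\}$. By \eqref{eq:c1}, for every minimal hypersurface $\Sigma\subset M\setminus S$, the difference between the averages of $F$ over $\Sigma$ and over $S$ is at least $C^{-1}/|\Sigma|$.
    \end{remark}

    \begin{remark}
        The component $K$ in Section \ref{sec:neck} was arbitrary. So if $S$ separates $M$, the hypersurfaces $\Sigma_k$ can be found on either side of it.
    \end{remark}

    Our argument loses a null set of parameters at each use of Fatou's lemma, and it gives no information about a prescribed metric. We have not been able to decide the following statement.

    \begin{conjecture}
        In every closed Riemannian manifold of dimension at least three, every smooth, closed, connected, embedded, strictly stable minimal hypersurface is a scar.
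    \end{conjecture}

\end{document}
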